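\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}
\numberwithin{equation}{section}
\addtocontents{toc}{\setcounter{tocdepth}{1}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\B}{\boldsymbol{B}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\p}{\partial}
\newcommand{\rb}{\partial^*\!}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\divr}{div}
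\DeclareMathOperator{\tr}{tr}

\title[Singular Minimizers of Elliptic Surface Energies]{Singular Minimizers of Elliptic Surface Energies\\ in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every uniformly elliptic anisotropic surface energy has singular minimizers once the dimension exceeds a threshold that depends only on the ellipticity ratio. The integrand is not assumed to be symmetric or close to area. It also has smooth entire minimizers that are not flat. Given a modulus of continuity for the Hessian of the integrand, the singular set can be taken to have codimension eight. The proof combines Dvoretzky's theorem with a new result: singularities of Simons type survive uniformly small perturbations of area that satisfy an explicit convexity bound.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

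Solutions of the oriented Plateau problem for hypersurfaces in $\R^n$ are smooth in the interior if $n\leq 7$, and may be singular if $n\geq 8$. When surface tension depends on direction, as it does for a crystal, area is replaced by an energy
\begin{align}\label{energy}
\sF_\Phi(E;U)=\int_{U\cap\rb E}\Phi(\nu_E)\,d\mathcal{H}^{n-1}.
\end{align}
Here $E$ is a set of locally finite perimeter, $\nu_E$ is its outer normal, and $\Phi$ is positive and one-homogeneous. The regularity theory for such energies, begun by Almgren \cite{Alm}, bounds the size of the singular set from above. It does not say whether a given integrand has any singular minimizer.

Simmons \cite{Simmons} showed that for the energies with integrand $\langle A(x)\nu,\nu\rangle^{1/2}$ and H\"older coefficients, the singular set of an almost-minimizer has dimension at most $n-8$. Freezing the coefficients gives a linear image of area, so for constant $A$ a linear image of the Simons cone attains this bound. No such change of variable exists for a general $\Phi$. One may therefore ask whether singularities are a feature of special integrands, which a suitable anisotropy could avoid in all dimensions. Our main result shows that this cannot be done with bounded ellipticity. We call $\Phi$ $(\lambda,\Lambda)$-elliptic if it is smooth away from the origin and
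\begin{align}\label{elliptic}
\lambda|\tau|^2\leq D^2\Phi(\nu)[\tau,\tau]\leq\Lambda|\tau|^2\qquad\text{whenever }|\nu|=1,\ \tau\perp\nu.
\end{align}
We do not require $\Phi$ to be even.

\begin{theorem}[Existence of singular minimizers]\label{main}
Let $\kappa\geq1$, and let $m$ be the least even integer with $m\geq8$ and $(m-3)^2>4\kappa(m-2)$, so that $m<4\kappa+6$. There is $n_0=n_0(\kappa)$ with the following property. If $n\geq n_0$ and $\Phi$ is a $(\lambda,\Lambda)$-elliptic integrand on $\R^n$ with $\Lambda/\lambda\leq\kappa$, then
\begin{enumerate}
\item[(i)] $\sF_\Phi$ has a minimizer in $\R^n$ whose singular set is a linear subspace of dimension $n-m$;
\item[(ii)] $\sF_\Phi$ has a minimizer in $\R^n$ whose boundary is smooth and not flat.
\end{enumerate}
\end{theorem}

No control of third derivatives enters here. With some control of the oscillation of the Hessian we recover the codimension known for area, however large the ellipticity ratio is.

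\begin{theorem}[Singular sets of codimension eight]\label{eight}
Let $\kappa\geq 1$ and let $\omega$ be a modulus of continuity. There is $n_1=n_1(\kappa,\omega)$ with the following property. If $n\geq n_1$ and $\Phi$ is a $(1,\kappa)$-elliptic integrand on $\R^n$ with
$\|D^2\Phi(\nu)-D^2\Phi(\nu')\|\leq\omega(|\nu-\nu'|)$ on $\SS^{n-1}$ in operator norm, then the conclusions of Theorem \ref{main} hold with $m=8$.
\end{theorem}

For example, this applies to every average of integrands $\langle A\nu,\nu\rangle^{1/2}$ whose matrices have eigenvalues in a fixed compact subinterval of $(0,\infty)$. Both theorems are deduced from the following result in a fixed dimension. Write $\|\Phi-1\|=\sup_{\SS^{m-1}}|\Phi-1|$.

\begin{theorem}[Persistence of singularities]\label{persistence}
Let $m\geq8$ be even, and let
\begin{align}\label{threshold}
\Lambda\geq\lambda>\lambda_m:=\frac{4(m-2)}{(m-3)^2}.
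\end{align}
There is $\eps=\eps(m,\lambda,\Lambda)>0$ with the following property. If $\Phi$ is a $(\lambda,\Lambda)$-elliptic integrand on $\R^m$ and $\|\Phi-1\|\leq\eps$, then $\sF_\Phi$ has a minimizer in $\R^m$ with exactly one singular point. It also has a minimizer in $\R^m$ whose boundary is smooth and not flat.
\end{theorem}

Since $\lambda_8=24/25<1$, it follows that every elliptic integrand that is $C^2$-close to area in $\R^n$, $n\geq8$, has a minimizer with an $(n-8)$-dimensional singular set. The constant $\lambda_m$ is the exact threshold below which arbitrarily small perturbations can make the Simons cone unstable; see Remark \ref{sharp}.

For area, Simons \cite{Simons} excluded singular minimizing cones when $n\leq7$, and Bombieri, De Giorgi and Giusti \cite{BDGG} proved that the Simons cone minimizes in $\R^8$. Federer \cite{Fed} obtained the dimension bound $n-8$. For general elliptic integrands, Schoen, Simon and Almgren \cite{SSA} proved that the singular set is $\mathcal{H}^{n-3}$-null, and Figalli \cite{Fig} extended this to $C^{1,1}$ integrands. Near the area integrand, the rigidity of the low dimensions persists \cite{SSA,Simon,CL}.

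The earlier singular examples known to us come with specially chosen integrands. Morgan \cite{Mor} found an integrand for which the cone over the Clifford torus minimizes in $\R^4$. Mooney and Yang \cite{MY1} did the same for all Lawson cones, and non-flat entire graphs for such integrands were constructed in \cite{MY2,QWW}. These constructions use rotational symmetry to reduce to ordinary differential equations. See \cite{DR} for a recent survey.

In our setting the integrand is given and has no symmetry. There is no monotonicity formula \cite{All}, and we do not look for an exact cone. The Hessian of $\Phi$ may differ from that of area by a large amount, so perturbation by linearization, as in \cite{CHS}, is unavailable. Instead we vary the boundary data through the Hardt--Simon foliation \cite{HS}. A linking argument gives a parameter at which minimizers change their topological type. At that parameter either a minimizer is singular, or two minimizers with the same boundary separate at some small scale. To exclude the second case we use the results of Edelen--Spolaor \cite{ES} and Simon--Solomon \cite{SS} for area, together with a Hardy inequality that tolerates rough coefficients. Following a surface through many scales while its approximating cone turns is in the spirit of the cone regions of \cite{Ede}. The passage to arbitrary integrands uses Milman's proof of Dvoretzky's theorem \cite{Dvo,MS}.

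We do not prove that $n_0$ can be chosen independently of $\kappa$, and our proof gives no explicit value for it. The smooth minimizers in (ii) are not claimed to be entire graphs. Our examples also leave open the question, raised in \cite{DR}, of singular sets of dimension between $n-4$ and $n-3$.

The paper is organized as follows. Section \ref{prelim} collects the facts we need about minimizers and the Simons cone. Section \ref{plateau} sets up the family of Plateau problems and locates the critical parameter. Section \ref{scales} describes minimizers down to the scale at which they stop looking conical. Section \ref{hardy} proves the key energy estimate, Proposition \ref{energy estimate}. Theorem \ref{persistence} is proved in Section \ref{proof section}, and Theorems \ref{main} and \ref{eight} in Section \ref{sections}.

\section{Preliminaries}\label{prelim}

We follow \cite{Mag} for sets of finite perimeter. The open ball of center $a$ and radius $r$ is $\B(a,r)$, and $\B_r=\B(0,r)$. Integrals over hypersurfaces are taken with respect to Hausdorff measure.

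\subsection{Elliptic integrands and their minimizers}\

Condition \eqref{elliptic} says that $\Phi-\lambda|\cdot|$ and $\Lambda|\cdot|-\Phi$ are convex.

\begin{definition}[Minimizer]
A set $E$ of locally finite perimeter is a \textbf{minimizer} of $\sF_\Phi$ in an open set $U$ if $\sF_\Phi(E;V)\leq\sF_\Phi(F;V)$ whenever $V$ is open and $E\Delta F\subset\subset V\subset\subset U$. Its \textbf{singular set} consists of the points of $U\cap\p E$ near which $\p E$ is not a smooth hypersurface.
\end{definition}

Until Section \ref{sections} we fix $m=2k\geq8$ and $\lambda,\Lambda$ as in \eqref{threshold}. All integrands are $(\lambda,\Lambda)$-elliptic on $\R^m$ with $\|\Phi-1\|\leq1/2$, and constants depend only on $m,\lambda,\Lambda$ unless stated otherwise. We let $\Phi_j$ denote a sequence of such integrands with $\|\Phi_j-1\|\to0$.

We use the following standard facts; see \cite[Lemma 2.8, Theorem 2.9]{DM}. Minimizers satisfy uniform volume and perimeter density estimates. We represent a minimizer by the open set of its points of density one, so $\p E$ is the support of the perimeter measure. Sequences of minimizers are precompact in $L^1_{\rm loc}$. A limit $E$ of minimizers $E_j$ minimizes $\sF_\Phi$ if the integrand is a fixed $\Phi$, and minimizes perimeter if the integrands are $\Phi_j$. In both cases
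\begin{align}\label{compact sets}
\text{compact subsets of $E$, or of $U\setminus\overline E$, eventually lie in $E_j$, or in $U\setminus\overline{E_j}$.}
\end{align}
Convexity of $\Phi$ gives
\begin{align}\label{lattice}
\sF_\Phi(E\cap F;U)+\sF_\Phi(E\cup F;U)\leq\sF_\Phi(E;U)+\sF_\Phi(F;U).
\end{align}
It also gives $|D\Phi|\leq1+\eps$ and $D\Phi(\nu)\cdot\nu\geq1-\eps$ when $\eps=\|\Phi-1\|$, and so
\begin{align}\label{gradient}
|D\Phi(\nu)-\nu|^2\leq5\|\Phi-1\|\qquad\text{for }|\nu|=1.
\end{align}

\begin{lemma}[Uniform regularity near half-spaces]\label{flat}
For each $\eta>0$ there is $\delta>0$ with the following property. Let $E$ minimize $\sF_\Phi$ in $\B(x,r)$, and let $H=\{y:(y-x)\cdot e<0\}$ with $|e|=1$. If $|(E\Delta H)\cap\B(x,r)|\leq\delta r^m$, then $\p E\cap\B(x,r/2)$ is a smooth graph on which $|\nu_E-e|\leq\eta$.
\end{lemma}

\begin{proof}
We have $\Phi(\nu)-D\Phi(e)\cdot\nu\geq\frac\lambda2|\nu-e|^2$. Comparing $E$ with $H$ inside a well chosen sphere therefore gives $\int_{\B(x,7r/8)\cap\rb E}|\nu_E-e|^2\leq C\delta r^{m-1}$. The density estimates confine $\p E$ to a thin slab in that ball. By \cite[Theorem 2.1]{Fig}, a minimizing boundary with small excess is a $C^{1,\beta}$ graph in a smaller cylinder. The smallness threshold, the exponent and the $C^{1,\beta}$ bound depend only on the dimension and on the ellipticity and $C^{1,1}$ bounds of the integrand. Interpolation makes the slope small, and Schauder theory gives smoothness.
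\end{proof}

\subsection{The Simons cone and its foliation}\

Write $x=(x',x'')\in\R^k\times\R^k$ and $S_0x=(-x',x'')$. Set
\begin{align*}
K_0=\{x:x\cdot S_0x<0\}=\{|x''|<|x'|\},\qquad\sC=\{RK_0:R\in O(m)\}.
\end{align*}
For $K=RK_0$ put $S_K=RS_0R^t$. The outer normal of $K$ is $S_Kx/|x|$. The map $K\mapsto S_K$ is a homeomorphism from $\sC$, with the $L^1_{\rm loc}$ topology, onto a compact set of matrices.

By \cite{BDGG,HS}, $K_0$ belongs to a strictly increasing family $\{K_s\}_{s\in\R}$ of $O(k)\times O(k)$-invariant perimeter minimizers in $\R^m$. Here $K_{\pm s}=sK_{\pm1}$ for $s>0$, the boundary $\p K_s$ is smooth for $s\neq0$, and $\overline{K_s}\subset K_{s'}$ for $s<s'$. The cone is strictly minimizing (see \cite{SS} and \cite[Section 2]{ES}). Thus, after normalization, $\p K_s$ is near infinity the normal graph over $\p K_0$ of a function with vanishing slope that equals
\begin{align}\label{decay}
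(\operatorname{sign}s)\,|s|^{1+\gamma}|x|^{-\gamma}(1+o(1)),\qquad 0<\gamma<\frac{m-3}{2}.
\end{align}

We measure distance to a cone by
\begin{align*}
\bd(E,K;a,\rho)=\rho^{-m}\big|(E\Delta(a+K))\cap\B(a,\rho)\big|.
\end{align*}

\begin{lemma}[Classification]\label{classification}
There is $\delta_0>0$ such that the following statements hold.
\begin{enumerate}
\item[(i)] If $F$ minimizes perimeter in $\R^m$ and $\min_{K\in\sC}\bd(F,K;0,\rho)\leq\delta_0$ for all large $\rho$, then $F=b+RK_s$ for some $b\in\R^m$, $R\in O(m)$, $s\in\R$.
\item[(ii)] If a minimizer $E$ of $\sF_\Phi$ or of perimeter satisfies $\min_{K\in\sC}\bd(E,K;a,\rho)\leq\delta_0$ for all small $\rho$, then $a$ is a singular point of $E$.
\item[(iii)] If $F^-\subset F^+$ are two sets of the form in (i), then $F^\pm=b+RK_{s^\pm}$ with the same $b$ and $R$, and $s^-\leq s^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (ii), take $\delta_0$ smaller than the distance from $\sC$ to the half-spaces, to $\varnothing$ and to $\R^m$.

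For (i), a blow-down of $F$ is a minimizing cone within $\delta_0$ of $\sC$. By \cite[Theorem 3.1]{ES}, a minimizing boundary sufficiently close to the Simons cone in a ball is, in a smaller ball, either smooth or has a single singular point whose tangent cone is a Simons cone. The blow-down is singular at its vertex by (ii), so it belongs to $\sC$ if $\delta_0$ is small. A minimizing boundary with such a blow-down is congruent to some $\p K_s$, by \cite{SS} (see also \cite[Section 3]{ES}).

For (iii), the blow-downs of $F^\pm$ are nested and have the same volume in $\B_1$, so they agree. We may thus assume $K_{s^-}\subset b+K_{s^+}$. Translating to infinity along a ray of $\p K_0$ gives $b\cdot\nu\geq0$ for each normal $\nu$ of $\p K_0$. These normals span $\R^m$ and come in opposite pairs. Hence $b=0$, and then $s^-\leq s^+$.
\end{proof}

\begin{definition}[Closeness to a cone]
A set $E$ is \textbf{$\eta$-close} to $K\in\sC$ at $(a,\rho)$ if, in the annulus $\{\rho/4\leq|x-a|\leq4\rho\}$, the set $E\Delta(a+K)$ lies within distance $\eta\rho$ of $a+\p K$ and
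\begin{align*}
\Big|\nu_E(x)-\frac{S_K(x-a)}{|x-a|}\Big|\leq\eta\qquad\text{for a.e. }x\in\rb E.
\end{align*}
\end{definition}

When $\eta$ is small, $\p E$ is then a Lipschitz hypersurface inside the annulus, and it is locally a graph of small slope. By Lemma \ref{flat} it is smooth wherever $E$ is a minimizer. The density estimates and Lemma \ref{flat}, applied in small balls along the cone, also give the following.

\begin{lemma}\label{volume to slope}
For each $\eta>0$ there is $\delta>0$ such that if $E$ minimizes $\sF_\Phi$ in $\B(a,8\rho)$ and $\bd(E,K;a,8\rho)\leq\delta$, then $E$ is $\eta$-close to $K$ at $(a,\rho)$.
\end{lemma}

\section{A Family of Plateau Problems}\label{plateau}

For $|t|\leq1/4$, let $\sM(\Phi,t)$ be the family of sets that minimize $\sF_\Phi(\,\cdot\,;\B_2)$ subject to $E\setminus\B_1=K_t\setminus\B_1$. It is nonempty by the direct method, and closed under unions and intersections by \eqref{lattice}. If $t_i\to t$ and $E_i\in\sM(\Phi,t_i)$, then a subsequence converges to an element of $\sM(\Phi,t)$. Indeed, replacing $K_t$ by $K_{t_i}$ outside $\B_1$ changes the energy of any competitor by an amount that tends to zero.

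\subsection{Convergence up to the boundary}

\begin{proposition}\label{boundary}
Let $t_j\to t$ and $E_j\in\sM(\Phi_j,t_j)$. Then $E_j\to K_t$. Suppose moreover that $t=0$ and $a_j\to0$, and let $\eta,\rho_0>0$. Then for large $j$ the set $E_j$ is $\eta$-close to $K_0$ at $(a_j,\rho)$ for all $\rho\in[\rho_0,1]$.
\end{proposition}

\begin{proof}
A subsequential limit $F$ agrees with $K_t$ outside $\B_1$ and satisfies $P(F;\B_2)\leq P(K_t;\B_2)$. So $F$ minimizes perimeter in $\R^m$. By Lemma \ref{classification} it is a moved copy of some $K_s$. Since it agrees with $K_t$ near infinity, it equals $K_t$.

Now let $t=0$. If a ball misses $K_{t_j}$, then removing a concentric ball from $E_j$ gives an admissible competitor, even when the ball meets $\p\B_1$. The usual lower volume estimate therefore holds for $E_j$ in such balls. The same is true for the complement in balls contained in $K_{t_j}$. Hence $E_j\Delta K_0$ lies in shrinking neighborhoods of $\p K_0$. By Lemma \ref{flat}, it remains to control $\nu_{E_j}$ near $\p\B_1$.

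Let $d_j$ be the signed distance to $\p K_{t_j}$, negative in $K_{t_j}$. In a fixed thin neighborhood $T$ of $\p K_0\cap\{1/2\leq|x|\leq 1\}$ it has uniform $C^2$ bounds, and $\nabla d_j$ is nearly orthogonal to $\hat x=x/|x|$. On the shell $\Omega=\{1-\sigma<|x|<1\}$ define
\begin{align*}
\psi=d_j-h(1-|x|),\qquad h(s)=A(2\sigma s-s^2),\qquad Z=D\Phi_j(\nabla\psi).
\end{align*}
We have $\nabla\psi=\nabla d_j+O(A\sigma)$ and $D^2\psi=2A\,\hat x\otimes\hat x+O(1+A\sigma)$ in $T\cap\Omega$. First fix $A$ large, and then take $\sigma$ small. By \eqref{elliptic},
\begin{align*}
\divr Z=\tr\big(D^2\Phi_j(\nabla\psi)D^2\psi\big)\geq\lambda A/2-C>0\qquad\text{in }T\cap\Omega.
\end{align*}

For $\tau>0$ let $G=E_j\cap\Omega\cap\{\psi>\tau\}$. Since $h(\sigma)>0$, for large $j$ this set lies in $T$ and stays away from the inner boundary of $\Omega$. Near a point of $\overline G\cap\p\B_1$ we have $d_j>0$, so $E_j$ is empty there outside $\B_1$. For a.e. $\tau$, therefore, $\rb G$ consists of a part $\Sigma_1\subset\rb E_j$ and a part $\Sigma_2\subset\{\psi=\tau\}$. Comparison with $E_j\setminus G$ and the inequality $Z\cdot\xi\leq\Phi_j(\xi)$ give
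\begin{align*}
\int_G\divr Z\leq\int_{\Sigma_1}\Phi_j(\nu_{E_j})-\int_{\Sigma_2}\Phi_j\Big(\frac{\nabla\psi}{|\nabla\psi|}\Big)\leq0.
\end{align*}
Thus $|G|=0$. We apply the same argument to the complement of $E_j$, with $-d_j$ and the integrand $\Phi_j(-\,\cdot\,)$, and obtain
\begin{align}\label{wedge}
(E_j\Delta K_{t_j})\cap\Omega\subset\{|d_j|\leq2A\sigma(1-|x|)\}.
\end{align}
In particular $\p\B_1$ carries no perimeter of $E_j$. Let $x\in\p E_j$ with $1-\sigma/2<|x|<1$, and put $\varrho=(1-|x|)/2$. By \eqref{wedge}, in $\B(x,\varrho)$ the set $E_j$ differs from a half-space with normal $\nabla d_j(x)$ by volume at most $C\sigma\varrho^m$. If $\sigma$ is small, Lemma \ref{flat} gives $|\nu_{E_j}(x)-\nabla d_j(x)|\leq\eta/2$. Since $\p K_{t_j}\to\p K_0$ smoothly away from the origin, this completes the proof.
\end{proof}

\subsection{Positive and negative minimizers}\

Let $D$ be the closed unit ball in $\R^k$. Define $\Gamma^\pm\colon\p D\to\p\B_{1/2}$ by $\Gamma^+(u)=(u/2,0)$ and $\Gamma^-(u)=(0,u/2)$.

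\begin{definition}[Type of a minimizer]
A minimizer $E$ in $\B_1$ is \textbf{positive} if $\Gamma^+$ extends to a continuous map $D\to E\cap\overline{\B}_{1/2}$. It is \textbf{negative} if $\Gamma^-$ extends to a continuous map $D\to\overline{\B}_{1/2}\setminus\overline E$.
\end{definition}

Flat disks show that $K_t$ is positive for $t>0$ and negative for $t<0$. By \eqref{compact sets}, each property is open under convergence of minimizers. Positivity passes to larger sets and negativity to smaller ones.

\begin{lemma}[Linking]\label{linking}
If $f^\pm\colon D\to\overline{\B}_{1/2}$ are continuous extensions of $\Gamma^\pm$, then their images meet. In particular, no minimizer is both positive and negative.
\end{lemma}

\begin{proof}
For $0\leq\theta\leq1$ set $G_\theta(u,v)=(1-\theta)(f^+(u)-f^-(v))+\theta(u/2,-v/2)$. Suppose $\theta>0$. If $|u|=1$, the first component of $G_\theta$ has norm at least $1/2-(1-\theta)/2>0$. If $|v|=1$, the same holds for the second component. So $G_\theta$ does not vanish on $\p(D\times D)$. Since $G_1$ has degree $\pm1$, the map $G_0$ has a zero in $D\times D$.
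\end{proof}

\begin{lemma}[The critical parameter]\label{critical}
Let $0<\tau\leq1/4$. Suppose that all elements of $\sM(\Phi,\tau)$ are positive and all elements of $\sM(\Phi,-\tau)$ are negative. Then there are $t\in[-\tau,\tau)$ and sets $E^-\subset E^*\subset E^+$ in $\sM(\Phi,t)$ such that
\begin{enumerate}
\item[(i)] $E^-$ is not positive and $E^+$ is not negative;
\item[(ii)] $E^*$ is a limit of positive sets in $\sM(\Phi,t_i)$, for some $t_i\in(t,\tau]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the parameters in $[-\tau,\tau]$ for which some minimizer is not positive. This set is closed, contains $-\tau$, and does not contain $\tau$. Let $t$ be its maximum, and let $E\in\sM(\Phi,t)$ be a set that is not positive. Let $E^*$ be a limit of elements of $\sM(\Phi,t_i)$ with $t_i\downarrow t$. These elements are positive, hence not negative, so $E^*$ is not negative. Take $E^-=E\cap E^*$ and $E^+=E\cup E^*$.
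\end{proof}

\section{The Conical Scales}\label{scales}

In this section $t_j\to0$, and $E_j^-\subset E_j^+$ belong to $\sM(\Phi_j,t_j)$. The two sets may coincide. Put
\begin{align*}
\bd_j(a,\rho)=\min_{K\in\sC}\big(\bd(E_j^-,K;a,\rho)+\bd(E_j^+,K;a,\rho)\big).
\end{align*}

\begin{proposition}[The last conical scale]\label{last scale}
After passing to a subsequence, there are $a_j\to0$ and $r_j\geq0$ with $r_j\to0$ such that
\begin{enumerate}
\item[(i)] $\bd_j(a_j,\rho_j)\to0$ whenever $\rho_j\in(0,1/2]$ and $r_j/\rho_j\to0$, also along subsequences;
\item[(ii)] either $r_j=0$ for all $j$, or $r_j>0$ for all $j$ and
\begin{align}\label{neck}
\frac{E_j^\pm-a_j}{r_j}\to RK_{s^\pm}
\end{align}
for some $R\in O(m)$ and $s^-\leq s^+$ with $(s^-,s^+)\neq(0,0)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $r_j$ be the infimum of those $r\in(0,1/2]$ for which some $a\in\overline{\B}_{1/8}$ satisfies $\bd_j(a,\rho)\leq\delta_0$ for all $\rho\in[r,1/2]$. Since $E_j^\pm\to K_0$, we have $r_j\to0$. By continuity of $\bd_j$, there is $a_j\in\overline{\B}_{1/8}$ with
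\begin{align}\label{trapped}
\bd_j(a_j,\rho)\leq\delta_0\qquad\text{for all }\rho\in(r_j,1/2].
\end{align}
By Lemma \ref{classification}(ii), any limit point of $a_j$ is a singular point of $K_0$. So $a_j\to0$.

Statement (i) is clear when $\rho_j$ is bounded below. If $\rho_j\to0$, then $(E_j^\pm-a_j)/\rho_j$ subconverge to nested perimeter minimizers in $\R^m$. By \eqref{trapped} these are within $\delta_0$ of $\sC$ at every scale about the origin. By Lemma \ref{classification} they are the same element of $\sC$. This proves (i).

For (ii), assume $r_j>0$ for all $j$. By \eqref{trapped} and Lemma \ref{classification}, a subsequence of $(E_j^\pm-a_j)/r_j$ converges to $b+RK_{s^\pm}$ with $s^-\leq s^+$. Replace $a_j$ by $a_j+r_jb$. This preserves (i) and gives \eqref{neck}.

Suppose $s^-=s^+=0$. Then $\bd_j(a_j,\rho_j)\to0$ for every sequence $\rho_j\in[r_j/2,1/2]$. This follows from \eqref{neck} along subsequences where $\rho_j/r_j$ is bounded, and from (i) along those where it diverges. So for large $j$ we have $\bd_j(a_j,\cdot)\leq\delta_0$ on $[r_j/2,1/2]$, which contradicts the definition of $r_j$.
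\end{proof}

\begin{corollary}\label{conical}
For each $\eta>0$ there is $L\geq1$ such that the following holds for large $j$. For every positive $\rho\in[Lr_j,1]$, both $E_j^-$ and $E_j^+$ are $\eta$-close at $(a_j,\rho)$ to one cone $K^\rho\in\sC$. We may take $K^{1/2}=K_0$ and, if $r_j>0$, $K^{Lr_j}=RK_0$.
\end{corollary}

\begin{proof}
Given $\delta>0$, Proposition \ref{last scale}(i) provides $L$ such that, for large $j$, $\bd_j(a_j,\rho)\leq\delta$ for all positive $\rho\in[Lr_j,1/2]$. Apply Lemma \ref{volume to slope} for $\rho\leq1/16$ and Proposition \ref{boundary} for $\rho\geq1/16$. For the last assertion, enlarge $L$ so that $\bd(RK_{s^\pm},RK_0;0,8L)\leq\delta/2$, and use \eqref{neck}.
\end{proof}

The cones $K^\rho$ may turn through a large angle as $\rho$ decreases. The next lemma shows that the type of a minimizer can still be read at a small scale.

\begin{lemma}[Moving the spheres inward]\label{moving}
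There is $\eta_1>0$ with the following property. Let $|a|\leq\eta_1$ and $0<\rho_0\leq1/4$. Suppose that $E$ is $\eta_1$-close to $K^\rho$ at $(a,\rho)$ for all $\rho\in[\rho_0,1/2]$, where $K^{1/2}=K_0$. Then, for some $R_0\in O(m)$ with $R_0K_0=K^{\rho_0}$,
\begin{enumerate}
\item[(i)] $\Gamma^+$ is homotopic in $E\cap\overline{\B}_{1/2}$ to $u\mapsto a+\rho_0R_0(u,0)$;
\item[(ii)] $\Gamma^-$ is homotopic in $\overline{\B}_{1/2}\setminus\overline E$ to $u\mapsto a+\rho_0R_0(0,u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pass from $\rho=1/2$ to $\rho=1/4$ and then to $\rho_0$ in finitely many steps, each shrinking the radius by a factor of at most two. Consecutive annuli overlap, so consecutive cones are as close as we wish if $\eta_1$ is small. Starting from the identity, we can therefore choose the corresponding orthogonal matrices consecutively close. Join consecutive spheres by the straight-line homotopy. At scale $\rho$ this homotopy stays in the annulus, on the correct side of $a+\p K^\rho$, and at distance at least $\rho/10$ from it. It stays in $\overline{\B}_{1/2}$ by convexity.
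\end{proof}

\section{The Energy Estimate}\label{hardy}

We now bound the gap between two minimizers with the same boundary data by a quantity that depends only on the innermost scale. This is the only place where the inequality $\lambda>\lambda_m$ is used.

\begin{proposition}[Energy estimate for the gap]\label{energy estimate}
There are $\eta_2>0$ and $C$ with the following property. Let $\|\Phi-1\|\leq\eta_2$, $|a|\leq1/8$ and $0<\rho_0\leq1/4$, and let $E^-\subset E^+$ belong to $\sM(\Phi,t)$. Suppose that for each $\rho\in[\rho_0,1]$ both sets are $\eta_2$-close to a common cone at $(a,\rho)$. Then
\begin{align}\label{gap}
\int_{\p E^-\cap\{2\rho_0\leq|x-a|\leq1\}}\frac{\dist(x,\p E^+)^2}{|x-a|^2}\leq C\rho_0^{m-1}.
\end{align}
\end{proposition}

\begin{proof}
Write $r=|x-a|$, $\Sigma=\p E^-\cap\{\rho_0/2<r<3/2\}$ and $\nu=\nu_{E^-}$. Gradients of functions on $\Sigma$ are tangential. In this proof, $o(1)$ denotes quantities that tend to zero with $\eta_2$, uniformly in all the other data.

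\emph{Step 1: Coordinates.} Let $S_i$ be the matrices of the given cones at the scales $2^i\rho_0\leq1$. Then $|S_i-S_{i+1}|=o(1)$. Take a partition of unity $\chi_i(r)$, with $\chi_i$ supported where $1/3<r/(2^i\rho_0)<3$ and $r|\chi_i'|\leq C$. Define
\begin{align*}
S(x)=\sum_i\chi_i(r)S_i,\qquad\bn(x)=\frac{S(x)(x-a)}{|S(x)(x-a)|}.
\end{align*}
On the exact cone $\p K_0$, the field $S_0x/|x|$ is the unit normal. Its tangential derivative is $B_0/|x|$, where $B_0$ is symmetric with eigenvalues $0$, $1$, $-1$ of multiplicities $1$, $k-1$, $k-1$. Since $r|\nabla S|=o(1)$, at a.e. point of $\Sigma$ we therefore have
\begin{align}\label{model}
\bn=\nu+o(1),\qquad r\nabla\bn|_{\nu^\perp}=B+o(1),\qquad\tr B=0,\quad\tr B^2=m-2,
\end{align}
for some symmetric endomorphism $B$ of $\nu^\perp$.

In a ball of radius a small fixed multiple of $r$, the surface $\Sigma$ is a graph of small slope and $\bn$ is nearly constant. So $(x,u)\mapsto x+u\bn(x)$ gives bi-Lipschitz coordinates for $x\in\Sigma$ and $|u|<\sigma_0r$, with $\sigma_0=\sigma_0(m)$. In these coordinates $E^-=\{u<0\}$ and $E^+=\{u<w(x)\}$, where $w$ is Lipschitz and
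\begin{align}\label{w}
\dist(x,\p E^+)\leq w\leq o(1)\,r,\qquad|\nabla w|=o(1).
\end{align}
The gradient bound follows from $(e+(\p_ew)\bn+w\,\p_e\bn)\cdot\nu_{E^+}=0$ for tangent vectors $e$. The sets $E^\pm$ agree outside $\B_1$, and $\Sigma$ crosses $\p\B_1$ transversally. Hence $w=0$ on $\Sigma\setminus\B_1$.

\emph{Step 2: The Lagrangian.} By the area formula, the energy of the graph of a Lipschitz function $u$ in these coordinates is $\int_\Sigma\sL(x,u,\nabla u)$, with $\sL=\Phi(\bN)$. Here $\bN(x,u,p)$ is the cross product of the vectors $e_i+p_i\bn+u\,\p_{e_i}\bn$, and $e_1,\dots,e_{m-1}$ is an orthonormal tangent basis oriented so that $\bN(x,0,0)=\nu$.

The vector $\bN$ is a polynomial in $z=u/r$, $p$, $\bn$ and $r\nabla\bn$. If the errors in \eqref{model} vanish, then
\begin{align*}
\bN=\det(I+zB)\big(\nu-(I+zB)^{-1}p\big).
\end{align*}
In that case, at $(z,p)=(0,0)$, its first derivative in the direction $(\dot z,\dot p)$ is $-\dot p$. The $\nu$-component of its second derivative in that direction is $-(m-2)\dot z^2$. In general, for $|z|+|p|=o(1)$, these two formulas hold up to errors of relative size $o(1)$.

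Differentiating in $(u,p)$,
\begin{align*}
D^2\sL=D^2\Phi(\bN)[D\bN,D\bN]+D\Phi(\bN)\cdot D^2\bN.
\end{align*}
We estimate the first term by \eqref{elliptic}. For the second we use $D\Phi(\bN)=\nu+o(1)$, which follows from \eqref{gradient}. For $|u|/r+|p|=o(1)$ this gives
\begin{align}\label{hessian}
D^2\sL[(\dot u,\dot p),(\dot u,\dot p)]\geq(\lambda-o(1))|\dot p|^2-(m-2+o(1))\frac{\dot u^2}{r^2},\qquad|D^2_p\sL|\leq C.
\end{align}
Neither the curvature of $\Sigma$ nor the continuity of $D^2\Phi$ enters this estimate.

\emph{Step 3: Comparison.} Let $\zeta=\zeta(r)\in[0,1]$ vanish for $r\leq\rho_0$, equal one for $r\geq2\rho_0$, and satisfy $|\zeta'|\leq2/\rho_0$. Put $f=\zeta w$ and $\varphi=\zeta^2w$. For $0\leq\tau\leq1$, the sets $\{u<\tau\varphi\}$ and $\{u<w-\tau\varphi\}$, extended by $E^-$ and $E^+$ respectively, lie between $E^-$ and $E^+$. So they are admissible in the Plateau problem. Consequently the function
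\begin{align*}
g(\theta)=\int_\Sigma D\sL(x,\theta w,\theta\nabla w)\cdot(\varphi,\nabla\varphi)
\end{align*}
satisfies $g(0)\geq0\geq g(1)$. Let $Q=\int_0^1D^2\sL(x,\theta w,\theta\nabla w)\,d\theta$, which is a symmetric bilinear form. We have
\begin{align*}
\zeta(w,\nabla w)=(f,\nabla f-w\nabla\zeta),\qquad(\varphi,\nabla\varphi)=\zeta(f,\nabla f+w\nabla\zeta),
\end{align*}
and therefore
\begin{align*}
0\geq g(1)-g(0)=\int_\Sigma Q[(f,\nabla f),(f,\nabla f)]-\int_\Sigma Q[(0,w\nabla\zeta),(0,w\nabla\zeta)].
\end{align*}
By \eqref{w} and \eqref{hessian},
\begin{align}\label{caccioppoli}
(\lambda-o(1))\int_\Sigma|\nabla f|^2-(m-2+o(1))\int_\Sigma\frac{f^2}{r^2}\leq C\int_\Sigma w^2|\nabla\zeta|^2\leq C\rho_0^{m-1}.
\end{align}

\emph{Step 4: Hardy's inequality.} For Lipschitz fields $X$ with compact support in $\Sigma\cap\B_1$, the first variation of $\sF_\Phi$ vanishes:
\begin{align*}
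\int_\Sigma D\Phi(\nu)\cdot\big((\divr_\Sigma X)\nu-(\nabla_\Sigma X)^t\nu\big)=0.
\end{align*}
By \eqref{gradient}, this implies $|\int_\Sigma\divr_\Sigma X|\leq o(1)\int_\Sigma|\nabla_\Sigma X|$. Take $X=f^2(x-a)/r^2$. This choice is justified by first replacing $f$ with $(f-\sigma)_+$ and then letting $\sigma\to0^+$. We have
\begin{align*}
\divr_\Sigma X\geq(m-3)\frac{f^2}{r^2}-\frac{2f|\nabla f|}{r},\qquad|\nabla_\Sigma X|\leq C\Big(\frac{f^2}{r^2}+\frac{f|\nabla f|}{r}\Big).
\end{align*}
The Cauchy--Schwarz inequality now gives
\begin{align*}
\Big(\frac{(m-3)^2}{4}-o(1)\Big)\int_\Sigma\frac{f^2}{r^2}\leq\int_\Sigma|\nabla f|^2.
\end{align*}
By \eqref{threshold}, $\lambda(m-3)^2/4>m-2$. For small $\eta_2$, \eqref{caccioppoli} thus yields $\int_\Sigma f^2/r^2\leq C\rho_0^{m-1}$. Together with \eqref{w}, this proves \eqref{gap}.
\end{proof}

\begin{remark}[The constant $\lambda_m$]\label{sharp}
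Consider integrands with the symmetry used in \cite{Mor,MY1}, namely $\Phi(\xi)=|\xi|\phi(\vartheta)$ with $\tan\vartheta=|\xi''|/|\xi'|$. Let $\phi$ be symmetric about $\pi/4$ and equal to one outside a short interval, with $\phi(\pi/4)=1$ and $\phi''(\pi/4)=\mu-1$, where $0<\mu<1$. Then $\p K_0$ is stationary, and its second variation on radial functions is $\int(\mu f_r^2-(m-2)f^2/r^2)$. This takes negative values exactly when $\mu<\lambda_m$. Such $\Phi$ can be chosen arbitrarily $C^1$-close to area, with $\Lambda=2$ and $\lambda$ arbitrarily close to $\mu$. This shows that the Simons cone itself can be lost below $\lambda_m$. We do not claim that all singular minimizers are lost.
\end{remark}

\section{Persistence of Singularities}\label{proof section}

\begin{proof}[Proof of Theorem \ref{persistence}]
It suffices to take an arbitrary sequence $\Phi_j$ with $\|\Phi_j-1\|\to0$ and prove the conclusion along a subsequence. Fix $\eta\leq\min\{\eta_1,\eta_2\}$ so small that minimizers are smooth where they are $\eta$-close to a cone.

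For fixed $\tau\in(0,1/4]$ and large $j$, all elements of $\sM(\Phi_j,\tau)$ are positive and all elements of $\sM(\Phi_j,-\tau)$ are negative. This follows from Proposition \ref{boundary} and \eqref{compact sets}. By a diagonal argument the same holds for some $\tau=\tau_j\to0$. Lemma \ref{critical} provides $t_j\to0$ and $E_j^-\subset E_j^*\subset E_j^+$. Apply Proposition \ref{last scale} and Corollary \ref{conical} to $E_j^\pm$.

\emph{Step 1: We have $r_j=0$.} Suppose instead that \eqref{neck} holds. If $s^->0$, then $R\overline{K_0}\cap\overline{\B}_L$ is a compact subset of $RK_{s^-}$. For large $j$ it therefore lies in $(E_j^--a_j)/r_j$. Apply Lemma \ref{moving} with $\rho_0=Lr_j$. The sphere in part (i) bounds a flat disk inside $E_j^-$, so $E_j^-$ is positive, contrary to its choice. In the same way, $s^+<0$ would make $E_j^+$ negative. Hence $s^-\leq0\leq s^+$. Since they are not both zero, $s^-<s^+$.

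Now apply Proposition \ref{energy estimate} with $\rho_0=Lr_j$, rescale by $r_j$, and let $j\to\infty$. Away from the origin the boundaries converge in $C^1$, by Lemma \ref{flat}. We obtain
\begin{align*}
\int_{\p K_{s^-}\setminus\B_{2L}}\frac{\dist(x,\p K_{s^+})^2}{|x|^2}\leq CL^{m-1}.
\end{align*}
On the other hand, \eqref{decay} and $s^-<s^+$ give $\dist(x,\p K_{s^+})\geq c|x|^{-\gamma}$ on $\p K_{s^-}$ near infinity, for some $c>0$. So the integral dominates a positive multiple of $\int^\infty r^{m-4-2\gamma}\,dr$. This diverges because $2\gamma<m-3$, a contradiction.

\emph{Step 2: A singular minimizer.} By Step 1 and Proposition \ref{last scale}(i),
\begin{align*}
\delta_j:=\sup_{0<\rho\leq1/2}\ \min_{K\in\sC}\bd(E_j^*,K;a_j,\rho)\leq\sup_{0<\rho\leq1/2}\bd_j(a_j,\rho)\to0.
\end{align*}
Fix a large $j$. By Lemma \ref{classification}(ii), $a_j$ is a singular point of $E_j^*$. Any blow-up $F$ of $E_j^*$ at $a_j$ minimizes $\sF_{\Phi_j}$ in $\R^m$, and is within $\delta_j$ of $\sC$ at every scale about the origin. So the origin is a singular point of $F$. By Lemma \ref{volume to slope} it is the only one.

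\emph{Step 3: For large $j$, every positive element of $\sM(\Phi_j,t)$ with $|t|\leq\tau_j$ is smooth in $\B_1$.} Otherwise, let $\tilde E_j$ be a sequence of counterexamples. Apply Section \ref{scales} to the pair $\tilde E_j\subset\tilde E_j$, obtaining $\tilde a_j$ and $\tilde r_j$.

Suppose $\tilde r_j=0$. Then $\tilde a_j\in\p\tilde E_j$. The disk that makes $\tilde E_j$ positive is a compact subset of $\tilde E_j$, so it misses a small closed ball about $\tilde a_j$. By Lemma \ref{moving}(ii), we can move $\Gamma^-$ into that ball without meeting $\tilde E_j$, and contract it there. This contradicts Lemma \ref{linking}.

Suppose $\tilde r_j>0$. Then $(\tilde E_j-\tilde a_j)/\tilde r_j$ converges to some $RK_s$ with $s\neq0$, whose boundary is smooth. By Lemma \ref{flat}, $\p\tilde E_j$ is smooth in $\B(\tilde a_j,L\tilde r_j)$ for large $j$. By Corollary \ref{conical} it is smooth in the rest of $\B_1$. This is again a contradiction.

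\emph{Step 4: A smooth minimizer that is not flat.} Fix a large $j$. By Lemma \ref{critical}(ii) and Step 3, the singular set $E_j^*$ is a limit of minimizers $F_i$ that are smooth in $\B_1$. Let $A_i$ be the second fundamental form of $\p F_i$.

A local bound on $|A_i|$ makes $\p F_i$ a single graph on balls of a definite size, since removing the slab between two nearby sheets would lower the energy. So $|A_i|$ is unbounded near $a_j$. Choose $x_i\in\p F_i\cap\B_{1/2}$ that maximizes $|A_i(x)|\dist(x,\p\B_{1/2})$. The sets $|A_i(x_i)|(F_i-x_i)$ have curvature at most two on balls that exhaust $\R^m$, and curvature one at the origin. The integrand $\Phi_j$ is fixed and smooth, so Schauder estimates give a smoothly convergent subsequence. The limit minimizes $\sF_{\Phi_j}$ in $\R^m$, is smooth, and is not flat.
\end{proof}

\section{Almost Euclidean Sections}\label{sections}

We now drop the assumption that $\Phi$ is close to area. The first step is to lift minimizers from a subspace. Since $\Phi$ need not be symmetric under reflection in the subspace, we average competitors rather than slice them.

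\begin{lemma}[Cylinders]\label{cylinders}
Let $\Phi$ be an elliptic integrand on $\R^n$ and let $V$ be a linear subspace. If $E\subset V$ minimizes $\sF_{\Phi|_V}$ in $V$, then $E\times V^\perp$ minimizes $\sF_\Phi$ in $\R^n$.
\end{lemma}

\begin{proof}
Let $F\Delta(E\times V^\perp)\subset\subset U\times W$, where $U\subset V$ and $W\subset V^\perp$ are open balls. Set $u(v)=|W|^{-1}\int_W1_F(v,y)\,dy$. Push the vector measure $|W|^{-1}D1_F$ on $U\times W$ forward to $U$. Its $V$-component becomes $Du$. Its $V^\perp$-component becomes zero, because $1_F-1_{E\times V^\perp}$ has compact support. Jensen's inequality and the coarea formula give
\begin{align*}
\frac{\sF_\Phi(F;U\times W)}{|W|}\geq\int_U\Phi(-Du)=\int_0^1\sF_{\Phi|_V}(\{u>s\};U)\,ds.
\end{align*}
Each set $\{u>s\}$ is a competitor for $E$. So the right side is at least $\sF_{\Phi|_V}(E;U)=|W|^{-1}\sF_\Phi(E\times V^\perp;U\times W)$.
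\end{proof}

We use concentration of measure in the following form \cite{GM}, \cite[Chapter 6]{MS}. Let $f\colon SO(n)\to\R$ have modulus of continuity $\omega$ for the Hilbert--Schmidt distance, and let $M$ be its median for Haar measure. Then
\begin{align}\label{concentration}
\mathbb{P}\big(|f-M|>\omega(\delta)\big)\leq Ce^{-cn\delta^2}\qquad\text{for all }\delta>0,
\end{align}
with absolute constants $c,C>0$.

\begin{proof}[Proof of Theorem \ref{main}]
Multiplying by a constant, we may assume that $\Phi$ is $(1,\kappa)$-elliptic. Subtracting a linear function from $\Phi$ changes neither \eqref{elliptic} nor the minimizers. So we may also assume that $D\Phi$ has mean zero on the sphere.

A convex one-homogeneous function $\Psi$ satisfies $\Psi(\xi)\geq D\Psi(\nu)\cdot\xi$ for all $\nu$. Average this inequality in $\nu$, for $\Psi=\Phi-|\cdot|$ and for $\Psi=\kappa|\cdot|-\Phi$. The result is $|\xi|\leq\Phi(\xi)\leq\kappa|\xi|$. In particular $\Phi$ is $\kappa$-Lipschitz.

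The choice of $m$ means that $1/\kappa>\lambda_m$. Let $\eps=\eps(m,1/\kappa,\kappa)$ be given by Theorem \ref{persistence}. Fix a finite $\eps/(2\kappa)$-net in $\SS^{m-1}\subset\R^m\subset\R^n$. For $\nu$ in the net, the functions $R\mapsto\Phi(R\nu)$ on $SO(n)$ are $\kappa$-Lipschitz and have a common median $M\in[1,\kappa]$. If $n\geq n_0(\kappa)$, then by \eqref{concentration} there is one $R$ for which all of them are within $\eps/2$ of $M$.

On $V=R\R^m$, the integrand $\Psi=\Phi|_V/M$ is therefore $(1/\kappa,\kappa)$-elliptic, and $\|\Psi-1\|\leq\eps$. Theorem \ref{persistence} gives two minimizers in $V$. One is singular only at the origin, and the other is smooth and not flat. By Lemma \ref{cylinders}, their products with $V^\perp$ prove (i) and (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{eight}]
Normalize $\Phi$ as in the previous proof, and let $\sigma>0$. For orthonormal pairs $(\nu,\tau)$ in $\R^8$, consider the functions
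\begin{align*}
R\mapsto\Phi(R\nu),\qquad R\mapsto D^2\Phi(R\nu)[R\tau,R\tau].
\end{align*}
Both have modulus of continuity $\omega(\delta)+2\kappa\delta$, in $R$ and in $(\nu,\tau)$. Their medians $M$ and $M'$ lie in $[1,\kappa]$ and do not depend on the pair. Apply \eqref{concentration} to a finite net of pairs. For $n$ large in terms of $\kappa,\omega,\sigma$, we find an $8$-dimensional subspace $V$ such that
\begin{align*}
|\Phi(\nu)-M|\leq\sigma,\qquad|D^2\Phi(\nu)[\tau,\tau]-M'|\leq\sigma
\end{align*}
for all orthonormal $\nu,\tau\in V$.

Along a unit-speed great circle $\nu(\vartheta)$ in $V$, the function $\phi=\Phi\circ\nu$ satisfies $\phi''+\phi=D^2\Phi(\nu)[\nu',\nu']$. Integrating over the circle gives $|M-M'|\leq2\sigma$. So $\Psi=\Phi|_V/M$ is $(1-3\sigma,1+3\sigma)$-elliptic, and $\|\Psi-1\|\leq\sigma$.

Take $\sigma=\min\{1/100,\ \eps(8,97/100,2)\}$, which is defined since $97/100>\lambda_8$. Theorem \ref{persistence} applies to $\Psi$, and Lemma \ref{cylinders} completes the proof.
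\end{proof}

\begin{thebibliography}{QWW26}

\bibitem[All74]{All} W. K. Allard, \emph{A characterization of the area integrand}, Symposia Mathematica XIV, Academic Press, 1974, 429--444.

\bibitem[Alm68]{Alm} F. J. Almgren, Jr., \emph{Existence and regularity almost everywhere of solutions to elliptic variational problems among surfaces of varying topological type and singularity structure}, Ann. of Math. \textbf{87} (1968), 321--391.

\bibitem[BDG69]{BDGG} E. Bombieri, E. De Giorgi, and E. Giusti, \emph{Minimal cones and the Bernstein problem}, Invent. Math. \textbf{7} (1969), 243--268.

\bibitem[CHS84]{CHS} L. Caffarelli, R. Hardt, and L. Simon, \emph{Minimal surfaces with isolated singularities}, Manuscripta Math. \textbf{48} (1984), 1--18.

\bibitem[CL26]{CL} L. Chen and J. Lan, \emph{A $C^2$-perturbative Bernstein theorem for anisotropic entire minimal graphs}, arXiv:2608.29117.

\bibitem[DM15]{DM} G. De Philippis and F. Maggi, \emph{Regularity of free boundaries in anisotropic capillarity problems and the validity of Young's law}, Arch. Ration. Mech. Anal. \textbf{216} (2015), 473--568.

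\bibitem[DR26]{DR} A. De Rosa, \emph{Lectures on existence and regularity of anisotropic minimal surfaces}, arXiv:2608.10275.

\bibitem[Dvo61]{Dvo} A. Dvoretzky, \emph{Some results on convex bodies and Banach spaces}, Proc. Internat. Sympos. Linear Spaces (Jerusalem, 1960), 1961, 123--160.

\bibitem[Ede24]{Ede} N. Edelen, \emph{Degeneration of 7-dimensional minimal hypersurfaces which are stable or have a bounded index}, Arch. Ration. Mech. Anal. \textbf{248} (2024).

\bibitem[ES23]{ES} N. Edelen and L. Spolaor, \emph{Regularity of minimal surfaces near quadratic cones}, Ann. of Math. \textbf{198} (2023); arXiv:1910.00441.

\bibitem[Fed70]{Fed} H. Federer, \emph{The singular sets of area minimizing rectifiable currents with codimension one and of area minimizing flat chains modulo two with arbitrary codimension}, Bull. Amer. Math. Soc. \textbf{76} (1970), 767--771.

\bibitem[Fig17]{Fig} A. Figalli, \emph{Regularity of codimension-1 minimizing currents under minimal assumptions on the integrand}, J. Differential Geom. \textbf{106} (2017), 371--391.

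\bibitem[GM83]{GM} M. Gromov and V. D. Milman, \emph{A topological application of the isoperimetric inequality}, Amer. J. Math. \textbf{105} (1983), 843--854.

\bibitem[HS85]{HS} R. Hardt and L. Simon, \emph{Area minimizing hypersurfaces with isolated singularities}, J. Reine Angew. Math. \textbf{362} (1985), 102--129.

\bibitem[Mag12]{Mag} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem[MS86]{MS} V. D. Milman and G. Schechtman, \emph{Asymptotic theory of finite dimensional normed spaces}, Lecture Notes in Math. 1200, Springer, 1986.

\bibitem[Mor91]{Mor} F. Morgan, \emph{The cone over the Clifford torus in $\R^4$ is $\Phi$-minimizing}, Math. Ann. \textbf{289} (1991), 341--354.

\bibitem[MY21]{MY1} C. Mooney and Y. Yang, \emph{A proof by foliation that Lawson's cones are $A_\Phi$-minimizing}, Discrete Contin. Dyn. Syst. \textbf{41} (2021), 5291--5302.

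\bibitem[MY24]{MY2} C. Mooney and Y. Yang, \emph{The anisotropic Bernstein problem}, Invent. Math. \textbf{235} (2024), 211--232.

\bibitem[QWW26]{QWW} Z. Qian, S. Wang, and J. Wei, \emph{Entire anisotropic minimal graphs over Lawson cones}, arXiv:2612.34675.

\bibitem[SSA77]{SSA} R. Schoen, L. Simon, and F. J. Almgren, Jr., \emph{Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals}, Acta Math. \textbf{139} (1977), 217--265.

\bibitem[Sim20]{Simmons} D. A. Simmons, \emph{Regularity of almost-minimizers of H\"older-coefficient surface energies}, arXiv:2008.06150.

\bibitem[Sim77]{Simon} L. Simon, \emph{On some extensions of Bernstein's theorem}, Math. Z. \textbf{155} (1977), 265--273.

\bibitem[SS86]{SS} L. Simon and B. Solomon, \emph{Minimal hypersurfaces asymptotic to quadratic cones in $\R^{n+1}$}, Invent. Math. \textbf{86} (1986), 535--551.

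\bibitem[Sim68]{Simons} J. Simons, \emph{Minimal varieties in Riemannian manifolds}, Ann. of Math. \textbf{88} (1968), 62--105.

\end{thebibliography}

\end{document}
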